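\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\B}[1]{{\dot B^1_{2,#1}}}
\newcommand{\ul}{u^{\mathrm{lin}}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\erf}{erf}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[3D critical NLS beyond the energy space]{Global well-posedness and
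scattering for the energy-critical nonlinear Schr\"odinger equation in $\R^3$
beyond the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global well-posedness and scattering for the defocusing quintic
Schr\"odinger equation in $\R^{1+3}$ for arbitrarily large data in the
scale-invariant Besov spaces $\B q$, $2\le q\le4$, with $L^{10}_{t,x}$ and
$L^4_tL^\infty_x$ bounds that depend only on the Besov norm. No symmetry is
assumed. The case $q=2$ is the theorem of Colliander, Keel, Staffilani, Takaoka
and Tao \cite{CKSTT}; for $q>2$ the energy is in general infinite. The
$L^4_tL^\infty_x$ bound fails for every $q>4$, and for $q<4$ our bounds are
exponential in a power of the norm. There is no induction on energy. We turn
the Lin--Strauss inequality into a weighted estimate for the low frequencies,
and use it to close an interaction Morawetz inequality above any band of
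frequencies that is nearly empty at one time. This limits the set of
frequencies from which the solution can draw energy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Critical NLS with infinite energy and main result}

This paper concerns the initial value problem
\begin{equation}\label{nls}
iu_t+\Delta u=F(u):=|u|^4u,\qquad u(0)=u_0,
\end{equation}
for $u:\R\times\R^3\to\mathbb C$. The flow conserves the energy
\[
E(u):=\int\frac12|\nabla u|^2+\frac16|u|^6\,dx,
\]
and the scaling $u\mapsto\lambda^{1/2}u(\lambda^2t,\lambda x)$ preserves both
the equation and the energy. For $\lambda\in2^\Z$ it also preserves each of the
Besov norms
\[
\|f\|_{\B q}:=\Big(\sum_{N\in2^\Z}\big(N\|P_Nf\|_{L^2}\big)^q\Big)^{1/q}.
\]
For $q=2$ this norm is equivalent to that of the energy space $\dot H^1$, and
it becomes strictly weaker as $q$ increases.

The local and small data theory in $\dot H^1$ is due to Cazenave and Weissler
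\cite{CW}. Large radial data were treated by Bourgain \cite{B99} and Grillakis
\cite{Gr}, and Tao \cite{Tao} later obtained a spacetime bound exponential in a
power of the energy in the radial case. Colliander, Keel, Staffilani, Takaoka
and Tao \cite{CKSTT} proved that every $u_0\in\dot H^1$ has a global solution
with $\|u\|_{L^{10}_{t,x}}\le C(E(u_0))$, where the function $C$ is a multiply
iterated tower of exponentials. Killip and Visan \cite{KV} gave a shorter proof
by compactness, and Su and Zhao \cite{SZ} recently settled the focusing problem
below the ground state.

For data that are \emph{small} in $\B\infty$, Planchon \cite{Pl} showed that
finite energy is not needed. Other classes of infinite energy data have been
studied by Schippa \cite{Sch}, in modulation spaces, and by Bai, Shen and Wu
\cite{BSW}, by means of an incoming/outgoing decomposition. To our knowledge,
global existence for all large data in $\B q$ was not known for any $q>2$. We
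prove it for $q\le4$.

\begin{theorem}\label{main}
Let $2\le q\le4$ and $A\ge2$. For every $u_0\in\B q(\R^3)$ with
$\|u_0\|_{\B q}\le A$, the problem \eqref{nls} has a unique global solution
$u\in C^0_t\B q\cap L^4_tL^\infty_x$. It obeys
\begin{equation}\label{main-st}
\int_\R\int_{\R^3}|u(t,x)|^{10}\,dx\,dt+\int_\R\|u(t)\|_{L^\infty_x}^4\,dt
\le\exp(C_q(A))
\end{equation}
and
\begin{equation}\label{main-en}
\sup_{t\in\R}\|u(t)-e^{it\Delta}u_0\|_{\dot H^1}\le C_q(A).
\end{equation}
One can take $C_q(A)=A^{C(q)}$ for $q<4$, and $C_4(A)=\exp\exp(A^C)$.
\end{theorem}

The range of $q$ in \eqref{main-st} is optimal: for $q>4$ the $L^4_tL^\infty_x$
norm is unbounded even on solutions with small Schwartz data (Proposition
\ref{sharp}). We do not know whether global existence persists for $q>4$; see
Section \ref{remarks-sec}. The theorem applies, for example, to
$\hat u_0(\xi)=b(\xi)|\xi|^{-5/2}(1+|\log|\xi||)^{-\alpha}$ with $b$ any
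bounded function and $\alpha>1/4$. When $|b|\sim1$, finite energy requires
$\alpha>1/2$.

The solutions scatter, and the convergence takes place in the energy norm.

\begin{corollary}\label{scat}
In the setting of Theorem \ref{main} there are $u_\pm\in\B q$ such that
\[
\|u(t)-e^{it\Delta}u_\pm\|_{\dot H^1}\to0\quad\text{as }t\to\pm\infty.
\]
The maps $u_0\mapsto u_\pm$ are bijections of $\B q$. They and their inverses
are Lipschitz on bounded sets.
\end{corollary}

One can split $u_0$ into a finite energy piece and a small remainder, as
Germain \cite{Ge} did for the critical wave equation. This does not reduce
Theorem \ref{main} to \cite{CKSTT} and \cite{Pl}. Perturbation theory needs the
remainder to be small in terms of the energy of the first piece, and that
energy diverges as the remainder shrinks. The danger is a solution which moves
to higher and higher (or lower and lower) frequencies and collects fresh energy
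at each of them. No conservation law forbids this.

Section \ref{overview-sec} contains a full outline of the proof; here we
describe the main point informally. Suppose that the nonlinear interactions
involve $n$ dyadic frequencies. These hold energy $\E\lesssim n^{1-2/q}$, so at
each time some band among them holds energy about $d=\E/n$, up to a logarithm.
Split $u=z+w$ at this band, with $z$ the low frequency part. The Morawetz
inequalities for $w$ contain the error term
\begin{equation}\label{enemy}
\iint|w|^5|z|\,dx\,dt.
\end{equation}
This is the term that forces the spatial truncation of the interaction Morawetz
inequality in \cite{CKSTT,KV}. In \cite{SZ} it is handled, for almost periodic
solutions, through the no-waste Duhamel formula. Our solutions have no
compactness. We use instead the linear estimate
\begin{equation}\label{weighted-intro}
\iint|e^{it\Delta}f|^2\mu\,dx\,dt\lesssim\|\nabla f\|_{L^2}^2\,
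\sup_{y\in\R^3}\iint\frac{\mu(t,x)}{|x-y|}\,dx\,dt\qquad(\mu\ge0).
\end{equation}
For $\mu=|w|^6$ the last factor is the quantity controlled by the Lin--Strauss
inequality \cite{LS}, while the interaction Morawetz inequality of
\cite{CKSTT04} controls $\iint|w|^4$. Cauchy--Schwarz then bounds
\eqref{enemy}, and the estimates close when $d\E\ll1$. This condition amounts
to $n^{1-4/q}\ll1$, which explains the exponent $4$. From the Morawetz bound we
find an earlier time at which everything the nonlinearity has produced above
the band has dispersed. So every concentration of $u$ is caused by a recent
concentration of $e^{it\Delta}u_0$ at a nearby frequency, and this bounds $n$.

Several ingredients come from earlier work. Pigeonholing an empty band, the
almost conservation of high frequency mass, and the $L^2_tL^1_x$ bound on the
nonlinearity all appear in \cite{CKSTT}, and the last is also central in
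\cite{SZ}. The dispersion of the distant past replaces induction on energy in
\cite{Tao}. Tracking the energy of the Duhamel term goes back to Bourgain
\cite{B98}, and Morawetz inequalities relative to a background wave are used in
work on almost sure scattering such as \cite{KMV}. Norms with less than one
derivative are used for perturbation theory in \cite{TV}. For related weighted
$L^2$ estimates, see \cite{KS} and its references.

Sections \ref{conserv-sec} and \ref{strichartz-sec} collect the Morawetz and
Strichartz estimates. Section \ref{overview-sec} reduces Theorem \ref{main} and
Corollary \ref{scat} to four propositions, which are proved in Sections
\ref{morawetz-sec}--\ref{energy-sec}. Section \ref{remarks-sec} discusses
sharpness and what remains open.

\subsection{Notation}

We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\le CY$ with an absolute constant
$C$. In particular, implied constants never depend on the parameters
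$\eta,A,\E$ introduced below. We abbreviate $\|f\|_p=\|f\|_{L^p(\R^3)}$, and
$L^{p,s}$ is the Lorentz space. The Fourier transform is normalized so that
$e^{it\Delta}$ has symbol $e^{-it|\xi|^2}$. A \emph{free wave} is a function of
the form $e^{it\Delta}f$. A function is called \emph{smooth} if it lies in
$C^1_tH^k_x$ for every $k$.

Fix a radial $\varphi\in C_c^\infty$ with $0\le\varphi\le1$, equal to $1$ for
$|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Let $P_{\le N}$ have symbol
$\varphi(\xi/N)$, and put $P_N=P_{\le N}-P_{\le N/2}$, $P_{>N}=1-P_{\le N}$ and
$P_{\le0}=0$. We write $f_N=P_Nf$ and so on. The letters $M,N,\nu$ denote
elements of $2^\Z$. We put $\dist(M,N)=|\log_2(M/N)|$, and
$f_\Gamma=\sum_{N\in\Gamma}f_N$ for $\Gamma\subset2^\Z$. For $q\le4$ the space
$\B q$ consists of those $f\in L^6$ with finite norm; it is complete by
\eqref{embed} below. Solutions are understood in the sense of Duhamel's
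formula.

\section{Local conservation laws and Morawetz inequalities}\label{conserv-sec}

Let $w$ be smooth, with $iw_t+\Delta w=\cN$. Following
\cite[Section 2]{CKSTT}, define
\[
p:=2\Im(\bar w\nabla w),\qquad\{f,g\}_m:=\Im(f\bar g),\qquad
\{f,g\}_p:=\Re(f\nabla\bar g-g\nabla\bar f).
\]
Then
\begin{align}
\partial_t|w|^2+\partial_jp_j&=2\{\cN,w\}_m,\label{mass}\\
\partial_tp_j+\partial_k\big(4\Re(\partial_j\bar w\,\partial_kw)
-\partial_j\partial_k|w|^2\big)&=2\{\cN,w\}_p^j.\label{momentum}
\end{align}
For $y\in\R^3$ put
\[
\cM_y:=\int\frac{x-y}{|x-y|}\cdot p\,dx,\qquad
\cF_y:=2\int\frac{x-y}{|x-y|}\cdot\{\cN,w\}_p\,dx,
\]
and let $\cM:=\int|w(y)|^2\cM_y\,dy$.

\begin{lemma}[Morawetz inequalities]\label{mor-lemma}
We have $|\cM_y|\lesssim\|w\|_{\dot H^{1/2}}^2$, and
\begin{align}
\partial_t\cM_y&\ge\cF_y,\label{one}\\
\partial_t\cM&\ge8\pi\|w\|_4^4+\int|w(y)|^2\cF_y\,dy
+2\int\{\cN,w\}_m(y)\,\cM_y\,dy.\label{two}
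\end{align}
\end{lemma}

The first bound is \cite[Lemma 2.1]{CKSTT04}. The inequalities come from the
computation in \cite[Section 10]{CKSTT}, without the spatial cutoff. Indeed,
\eqref{momentum} gives
\[
\partial_t\cM_y=8\pi|w(y)|^2+4\int\frac{|\nabla^\perp_yw|^2}{|x-y|}\,dx+\cF_y,
\]
where $\nabla^\perp_y$ is the part of the gradient orthogonal to $x-y$. In
$\partial_t\cM$, the term produced by the current in \eqref{mass} is dominated
by the term containing $\nabla_y^\perp w$, by Cauchy--Schwarz.

We shall apply this to the difference of two (approximate) solutions.

\begin{lemma}\label{brackets}
Let $z,w$ be smooth, $G:=F(z+w)-F(z)$ and $\zeta:=|z|+|\nabla z|$. Then
\[
\{G,w\}_m=O(|w|^5\zeta+|w|^2\zeta^4),\qquad
\{G,w\}_p=-\nabla\Pi+O(|w|^5\zeta+|w|^2\zeta^4),
\]
where $\Pi$ is a real homogeneous sextic polynomial in $z,\bar z,w,\bar w$
with $\Pi\ge\frac12|w|^6-C|w|^2\zeta^4$.
\end{lemma}

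\begin{proof}
The first claim holds because $\{F(w),w\}_m=0$ and
$|G-F(w)|\lesssim|w|^4|z|+|w||z|^4$. For the second, put
\[
W:=\tfrac16(|z+w|^6-|z|^6)-\Re(F(z)\bar w),\qquad Q:=G-F'(z)w,
\]
where $F'(z)$ is the real-linear derivative of $F$. It is symmetric, being the
Hessian of $|z|^6/6$. Hence $\nabla W=\Re(G\nabla\bar w)+\Re(Q\nabla\bar z)$,
and
\[
\{G,w\}_p=2\Re(G\nabla\bar w)-\nabla\Re(G\bar w)
=-\nabla\Pi-2\Re(Q\nabla\bar z),\qquad\Pi:=\Re(G\bar w)-2W.
\]
Now $|Q|\lesssim|w|^5+|w|^2|z|^3$ and
$|\Pi-\frac23|w|^6|\lesssim|w|^5|z|+|w|^2|z|^4$. Young's inequality gives the
lower bound on $\Pi$.
\end{proof}

\section{Strichartz theory in Besov spaces}\label{strichartz-sec}

\subsection{Linear estimates}

Bernstein's inequality and real interpolation \cite{BL} give, for fixed
$1\le p<r<\infty$ and $1\le s\le\infty$,
\begin{equation}\label{embed}
\|f\|_{L^{r,s}}\lesssim\big\|N^{3/p-3/r}\|f_N\|_p\big\|_{\ell^s_N}.
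\end{equation}
In particular $\|f\|_6\lesssim\|f\|_{\B4}$. The dispersive estimate and
Bernstein give
\begin{equation}\label{disp}
\|e^{it\Delta}f_N\|_\infty+\|e^{it\Delta}f_{\le N}\|_\infty
\lesssim\min(N^3,|t|^{-3/2})\|f\|_1.
\end{equation}
We use the Lorentz form of the endpoint Strichartz estimate
\cite[Theorem 10.1]{KT}: if $if_t+\Delta f=G_1+G_2$ on an interval containing
$t_0$, then
\begin{equation}\label{strich}
\|f\|_S:=\|f\|_{L^\infty_tL^2_x}+\|f\|_{L^2_tL^{6,2}_x}
\lesssim\|f(t_0)\|_2+\|G_1\|_{L^1_tL^2_x}+\|G_2\|_{L^2_tL^{6/5,2}_x}.
\end{equation}
With Bernstein's inequality this yields
\begin{equation}\label{L2inf}
\|e^{it\Delta}f\|_{L^2_tL^\infty_x}\lesssim N^{1/2}\|f\|_2
\quad\text{if $\hat f$ is supported in $|\xi|\le2N$.}
\end{equation}

\begin{lemma}\label{four-lemma}
On any interval containing $t_0$, and for $2\le q\le4$,
\begin{align}
\|f\|_{L^4_tL^\infty_x}&\lesssim\big\|N\|f_N\|_S\big\|_{\ell^4_N},\label{four}\\
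\|f\|_{L^\infty_t\B q}+\|f\|_{L^4_tL^\infty_x}
&\lesssim\|f(t_0)\|_{\B q}+\|if_t+\Delta f\|_{L^1_t\B q}.\label{four-b}
\end{align}
\end{lemma}

\begin{proof}
We argue as in \cite[Lemma 3.1]{CKSTT}. Let $s_N=N\|f_N\|_S$. By Bernstein,
$\|f_N\|_{L^\infty_{t,x}}\lesssim N^{1/2}s_N$ and
$\|f_N\|_{L^2_tL^\infty_x}\lesssim N^{-1/2}s_N$. So
\[
\|f\|_{L^4_tL^\infty_x}^4
\lesssim\sum_{N_1\le\dots\le N_4}\Big(\frac{N_1N_2}{N_3N_4}\Big)^{1/2}
\prod_is_{N_i}
\le\sum_{N_1\le\dots\le N_4}\Big(\frac{N_1}{N_4}\Big)^{1/2}\sum_is_{N_i}^4
\lesssim\sum_Ns_N^4.
\]
This and \eqref{strich} give \eqref{four-b} for free waves. The general case
follows from Duhamel's formula and Minkowski's inequality.
\end{proof}

\subsection{A weighted estimate}

\begin{lemma}\label{weighted}
Let $J$ be a compact interval containing $t_0$, let $\mu\ge0$ be bounded and
integrable on $J\times\R^3$, and put
$H:=\sup_y\int_J\int\mu(t,x)|x-y|^{-1}dx\,dt$. Then for smooth $f$,
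\[
\int_J\int|f|^2\mu\,dx\,dt\lesssim H\big(\|\nabla f(t_0)\|_2
+\|\nabla(if_t+\Delta f)\|_{L^1_tL^2_x}\big)^2.
\]
\end{lemma}

\begin{proof}
By Minkowski's inequality it suffices to prove \eqref{weighted-intro}. For
$\tau>0$ the convolution kernel of $e^{\tau\Delta}(-\Delta)^{-1}$ is the
Newtonian potential of a Gaussian, namely
\[
\frac1{4\pi|x|}\erf\Big(\frac{|x|}{2\sqrt\tau}\Big).
\]
By analytic continuation this holds for $\Re\tau>0$. The error function is
bounded on the sector $|\arg|\le\pi/4$, so the kernel is $O(1/|x|)$ uniformly
in $\tau$. For $\eps>0$ let
$Tg:=\mu^{1/2}e^{(\eps+it)\Delta}|\nabla|^{-1}g$. The kernel of $TT^*$ on
$J\times\R^3$ is
\[
O\big(\mu(t,x)^{1/2}|x-x'|^{-1}\mu(t',x')^{1/2}\big).
\]
Schur's test with the function $\mu^{1/2}$ gives $\|TT^*\|\lesssim H$. Let
$\eps\to0$ and use Fatou's lemma.
\end{proof}

\subsection{Quintilinear estimates}

Since $F$ is a quintic polynomial, $P_NF(f_{\le N/32})=0$. Thus $P_NF(f)$ is
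the projection of $F(f)-F(f_{\le N/32})$, and
\begin{equation}\label{para}
|F(f)-F(f_{\le N/32})|\lesssim(|f|+|f_{\le N/32}|)^4|f_{>N/32}|.
\end{equation}
By Bernstein's inequality it follows that
\begin{equation}\label{L1}
\|P_NF(f)\|_1\lesssim\|f_{\le N/32}\|_8^4\|f_{>N/32}\|_2+\|f_{>N/32}\|_5^5
\lesssim N^{-1/2}\|f\|_{\B4}^5.
\end{equation}
Next, suppose that $f=f^\flat+f^\sharp$. By \eqref{para} and H\"older's
inequality in Lorentz spaces we can write $P_NF(f)=G_1+G_2$ with
\begin{align}
N\|G_1\|_{L^1_tL^2_x}&\lesssim\sum_{M>N/32}\frac NM
\int\|f^\flat(t)\|_\infty^4\,M\|f_M(t)\|_2\,dt,\label{flat}\\
N\|G_2\|_{L^2_tL^{6/5,2}_x}&\lesssim\|f^\sharp\|_{L^\infty_tL^{6,\infty}_x}^4
\sum_{M>N/32}\frac NM\,M\|f_M\|_S.\label{sharp-est}
\end{align}

We also need the fact that distant frequencies interact weakly. For a smooth
solution $u$ of \eqref{nls} on an interval containing $0$, put
\begin{equation}\label{gy}
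c_N:=N\|P_Nu_0\|_2,\qquad g_N:=N\|P_NF(u)\|_{L^1_tL^2_x},\qquad y_N:=c_N+g_N.
\end{equation}

\begin{lemma}\label{quint}
For every $\Gamma\subset2^\Z$,
\begin{align}
\sum_NN\|P_NF(u_\Gamma)\|_{L^1_tL^2_x}&\lesssim\sum_{N\in\Gamma}y_N^5,
\label{q1}\\
N\|P_N(F(u)-F(u_\Gamma))\|_{L^1_tL^2_x}
&\lesssim2^{-\dist(N,\Gamma^c)/4}\sup_My_M^5.\label{q2}
\end{align}
\end{lemma}

\begin{proof}
Bourgain's bilinear estimate (\cite{B98}; see \cite[Theorem 4.18]{Clay}) states
that
\[
\|e^{it\Delta}f_M\,e^{it\Delta}g_N\|_{L^2_{t,x}}
\lesssim MN^{-1/2}\|f_M\|_2\|g_N\|_2\qquad(M\le N).
\]
By Duhamel and Minkowski, $\|u_Mu_N\|_{L^2_{t,x}}\lesssim N^{-3/2}y_My_N$. Let
$N_1\le\dots\le N_5$. Place $u_{N_1},u_{N_2}$ in $L^\infty_{t,x}$, $u_{N_4}$ in
$L^2_tL^\infty_x$, and $u_{N_3}u_{N_5}$ in $L^2_{t,x}$. This gives
\[
N\|P_N(u_{N_1}\cdots u_{N_5})\|_{L^1_tL^2_x}
\lesssim\frac N{N_5}\Big(\frac{N_1}{N_5}\Big)^{1/2}\prod_iy_{N_i},
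\]
also when some factors are conjugated. The left side vanishes unless
$N\le32N_5$. It is therefore $O(2^{-D/2}\sum_iy_{N_i}^5)$, where $D$ is the
diameter of $\{N,N_1,\dots,N_5\}$ with respect to $\dist$. If one of the six
frequencies is fixed, there are $O((1+D)^5)$ choices of the others with
diameter $D$. Summing proves \eqref{q1}. It also proves \eqref{q2}, since every
term there has some $N_i\notin\Gamma$.
\end{proof}

\subsection{A norm for the small data theory}

We need a norm in which small data theory applies regardless of the size of the
energy. For measurable $\Omega\subset\R$ define
\begin{gather*}
\gamma_N(f):=N^{1/4}\|f_N\|_4,\qquad
x_N(f;\Omega):=\Big(N^2\int_\Omega\gamma_N(f(t))^{16}\,dt\Big)^{1/16},\\
\|f\|_{X(\Omega)}:=\|x_N(f;\Omega)\|_{\ell^6_N}.
\end{gather*}
Let $f$ be a free wave and $b_N=N\|f_N(0)\|_2$. Bernstein's inequality and the
$L^{8/3}_tL^4_x$ Strichartz estimate give
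\begin{equation}\label{gamma}
\gamma_N(f(t))\lesssim b_N,\qquad
N^2\int_\R\gamma_N(f(t))^{8/3}\,dt\lesssim b_N^{8/3}.
\end{equation}
Consequently
\begin{equation}\label{xfree}
x_N(f;\Omega)\lesssim\min\Big(b_N,\ (N^2|\Omega|)^{1/16}b_N,\
b_N^{1/6}\sup_{t\in\Omega}\gamma_N(f(t))^{5/6}\Big).
\end{equation}

\begin{lemma}\label{exotic}
Let $f$ be smooth, $\Omega$ bounded, and
$D(t):=\int_{\Omega\cap(-\infty,t)}e^{i(t-s)\Delta}F(f(s))\,ds$. Then
\[
\|D\|_{X(\R)}+\sup_{t,N}\gamma_N(D(t))\lesssim\|f\|_{X(\Omega)}^5.
\]
\end{lemma}

\begin{proof}
Note that $x_N(f;\Omega)=N^{3/8}\|f_N\|_{L^{16}_tL^4_x(\Omega)}$. By
\eqref{embed} and Minkowski,
$\|f\|_{L^{16}_tL^8_x(\Omega)}\lesssim\|f\|_{X(\Omega)}$. So \eqref{para} gives
\[
N^{3/8}\|P_NF(f)\|_{L^{16/5}_tL^{4/3}_x(\Omega)}
\lesssim\|f\|_{X(\Omega)}^4\sum_{M>N/32}(N/M)^{3/8}x_M(f;\Omega).
\]
The $\ell^6$ norm of the right side is $O(\|f\|^5_{X(\Omega)})$. At frequency
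$N$ the propagator maps $L^{4/3}$ to $L^4$ with norm
$O(\min(N^{3/2},|t|^{-3/4}))$. Convolution with this function maps
$L^{16/5}_t$ to $L^{16}_t$ by the Hardy--Littlewood--Sobolev inequality, and
to $L^\infty_t$ with norm $O(N^{1/8})$ by H\"older's inequality.
\end{proof}

\subsection{Perturbation theory}

Let $2\le q\le4$ and $\omega=\|f\|_\infty+\|g\|_\infty$. Write $F(f)-F(g)$ as a
sum of five products, each containing one factor $f-g$ or its conjugate. As in
\eqref{para}, a product contributes to frequency $N$ only if one of its factors
has frequency above $N/32$. Placing that factor in $L^2$ gives
\begin{equation}\label{tame}
\|F(f)-F(g)\|_{\B q}\lesssim\omega^4\|f-g\|_{\B q}
+\omega^3(\|f\|_{\B q}+\|g\|_{\B q})\|f-g\|_\infty.
\end{equation}

\begin{lemma}\label{lip}
Let $u,u'$ be solutions on an interval $I\ni t_0$, possibly unbounded, whose
norms in $L^\infty_t\B q\cap L^4_tL^\infty_x$ are at most $Y$. Then
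\[
\|u-u'\|_{L^\infty_t\B q\cap L^4_tL^\infty_x}
\le C(Y)\|u(t_0)-u'(t_0)\|_{\B q}.
\]
\end{lemma}

\begin{proof}
Cut $I$ at $t_0$, and into $O(1+(Y/\eps)^4)$ intervals on which both
$L^4_tL^\infty_x$ norms are at most $\eps$. Choose $\eps$ so that
$\eps^4+\eps^3Y$ is small. On each interval apply \eqref{four-b} to $u-u'$, and
absorb the nonlinear term by \eqref{tame}.
\end{proof}

\section{Overview of the proof}\label{overview-sec}

\subsection{Zeroth stage: Parameters and the bootstrap hypothesis}

By \cite[Theorem 1.1 and Corollary 1.2]{CKSTT}, data in
$H^\infty=\bigcap_kH^k$ have global smooth solutions. We use this only
qualitatively. Until Section \ref{conclusion-sec}, $u$ is such a solution with
$\|u_0\|_{\B q}\le A$, and we write
\[
\ul:=e^{it\Delta}u_0,\qquad v:=u-\ul.
\]

Fix a small absolute constant $\eta\in2^\Z$, and let
$K:=\lceil(A/\eta)^{12}\rceil$. With $c_N$ as in \eqref{gy} we have
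$\sum c_N^4\le A^4$, so at most $K$ frequencies satisfy $c_N>\eta^3A^{-2}$. Let
$\cS$ be a set of $K$ frequencies containing them all. Then
\begin{equation}\label{tail}
\sum_{N\notin\cS}c_N^6\le\eta^6.
\end{equation}
Let $\Sigma(n)$ be the sum of the $n$ largest among the numbers $c_N^2$.

\begin{lemma}\label{choice}
There is $\E\in2^\Z$ such that
\begin{equation}\label{E-cond}
\E\ge(A/\eta)^{300}\quad\text{and}\quad K\Sigma(L)\le\eta\E,
\qquad\text{where }L:=\eta^{-2}\E^2\log_2\E.
\end{equation}
Moreover one can take $\E\le A^{C(q)}$ if $q<4$, and $\E\le\exp\exp(A^C)$ if
$q=4$.
\end{lemma}

\begin{proof}
If $q<4$, then $\Sigma(L)\le A^2L^{1-2/q}$ and $2(1-2/q)<1$. So \eqref{E-cond}
holds as soon as $\E$ exceeds a suitable power of $A$.

Let $q=4$, and let $L_j=\eta^{-2}4^jj$ be the value of $L$ for $\E=2^j$. The
ranges $L_j\le n<2L_j$ are disjoint, so Hardy's inequality gives
\[
\sum_{j\ge1}\frac{\Sigma(L_j)^2}{L_j}
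\lesssim\sum_{n\ge1}\Big(\frac{\Sigma(n)}n\Big)^2\lesssim\sum_Nc_N^4\le A^4.
\]
If the second condition in \eqref{E-cond} fails for $\E=2^j$, then the $j$th
term on the left exceeds $\eta^4/(K^2j)$. If it fails for all $j_0\le j\le j_1$,
where $j_0=\lceil300\log_2(A/\eta)\rceil$, then
$\log(j_1/j_0)\lesssim\eta^{-4}K^2A^4$. The claim follows.
\end{proof}

Fix such $\E$ and $L$, and put
\[
R:=2^L,\qquad\Lambda:=\E^{70},\qquad\sigma:=\E^{-300}.
\]
Since $\eta$ is small, $\E$ exceeds any absolute constant that we meet, and $R$
exceeds any fixed power of $\E$. We work on an interval $I_*=[0,T_*]$ on which
\begin{equation}\label{boot}
\sup_{t\in I_*}\|\nabla v(t)\|_2^2\le\E,
\end{equation}
and we aim to improve this bound by a factor of two. By \eqref{boot} and
\eqref{embed},
\begin{equation}\label{bdd}
\|u(t)\|_{\B4}+\|u(t)\|_6\lesssim\E^{1/2}\qquad(t\in I_*).
\end{equation}

\subsection{First stage: Frequency gaps and quiet times}

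\begin{definition}
A pair $(s,\nu)\in I_*\times2^\Z$ is a \emph{gap} if
\[
\sum_{\sigma\nu\le N\le\nu/\sigma}N^2\|u_N(s)\|_2^2\le\eta/\E.
\]
\end{definition}

\begin{lemma}\label{gaps}
For every $s\in I_*$ and every $N$ there is a gap $(s,\nu)$ with
$N<\sigma\nu$ and $\nu/\sigma\le RN$.
\end{lemma}

\begin{proof}
We have $\sum_{N<M\le RN}M^2\|u_M(s)\|_2^2\lesssim\Sigma(L)+\E\lesssim\E$. This
range contains $\gtrsim L/\log_2\E=\eta^{-2}\E^2$ disjoint bands of the form
$[\sigma\nu,\nu/\sigma]$. One of them contributes $O(\eta^2/\E)$.
\end{proof}

The next proposition contains all of the large data analysis. Its first part
says that a gap persists for a while. Its second part says that during this
period there is a time at which everything the nonlinearity has ever produced
above the gap is dispersed, and remains so under the free flow.

\begin{proposition}[A gap yields a quiet time]\label{quiet}
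Let $(s,\nu)$ be a gap, and let $J\subset I_*$ be a compact interval containing
$s$ with $|J|\le\Lambda^2\nu^{-2}$. Then
\begin{equation}\label{quiet-a}
\sum_{N\le\nu}N^2\big\|u_N(t)-e^{i(t-s)\Delta}u_N(s)\big\|_2^2\lesssim\E^{-1}
\qquad(t\in J).
\end{equation}
If $|J|=\Lambda^2\nu^{-2}$, then the right half of $J$ contains a time $t_*$,
called a \emph{quiet time}, with the following property. For every
$a\in[0,t_*]$, the free wave
$D(t):=e^{i(t-t_*)\Delta}u(t_*)-e^{i(t-a)\Delta}u(a)$ obeys
\begin{equation}\label{quiet-b}
\sup_{N>\nu,\ t\ge t_*}\gamma_N(D(t))
+\Big(\sum_{N>\nu}x_N(D;[t_*,\infty))^6\Big)^{1/6}\lesssim\E^{-1}.
\end{equation}
\end{proposition}

This is proved in Sections \ref{morawetz-sec} and \ref{quiet-sec}.

\subsection{Second stage: Locating the concentration of $u$}

We first record the times at which the free evolution concentrates. For
$M\in\cS$ let
\[
\Phi_M:=\{t\in\R:\gamma_M(\ul(t))>\lambda\},\qquad\lambda:=(\eta/(KA))^2.
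\]
By \eqref{xfree},
\begin{equation}\label{off}
x_M(\ul;\R\setminus\Phi_M)\lesssim A^{1/6}\lambda^{5/6}\le\eta/K.
\end{equation}
The function $\gamma_M(\ul(t))$ has Lipschitz constant $O(AM^2)$. So any
interval of length $M^{-2}$ which meets $\Phi_M$ contains a subinterval of
length $\gtrsim\lambda/(AM^2)$ on which this function exceeds $\lambda/2$. By
\eqref{gamma}, $\Phi_M$ can be covered by $O((A/\lambda)^4)$ closed intervals
of length $M^{-2}$. The total number $K'$ of these intervals, over all
$M\in\cS$, obeys
\begin{equation}\label{Kprime}
K'\lesssim(A/\eta)^{120}\le\eta\E^{1/2}.
\end{equation}
Now define
\[
\cT_N:=\bigcup_{M\in\cS:\ \dist(M,N)\le L}\big(\Phi_M+[0,R^2N^{-2}]\big).
\]
Then
\begin{equation}\label{T-size}
|\cT_N|\lesssim K'R^2N^{-2},\qquad\text{and}\qquad
\cT_N=\emptyset\ \text{ if }\dist(N,\cS)>L.
\end{equation}

\begin{proposition}[Concentration is caused by the data]\label{cause}
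For every $N$ and every $t_0\in I_*\setminus\cT_N$ we have
$\gamma_N(u(t_0))\lesssim\eta$.
\end{proposition}

We prove this in Section \ref{cause-sec}. In Section \ref{st-sec} we combine it
with \eqref{T-size} to obtain spacetime bounds.

\begin{proposition}[Spacetime bounds]\label{spacetime}
On $I_*$, with $y_N$ as in \eqref{gy},
\[
\|u\|_{L^4_tL^\infty_x}\lesssim R^4,\qquad\|y_N\|_{\ell^4}\lesssim R^{20}.
\]
\end{proposition}

\subsection{Third stage: Limiting the intake of energy}

By Proposition \ref{cause} the solution never concentrates at frequencies far
from $\cS$. We show in Section \ref{energy-sec} that these frequencies supply
only $O(A^{26})$ of energy to $v$, however much they hold. The other
frequencies hold $O(\eta\E)$ by \eqref{E-cond}. This gives:

\begin{proposition}[Improved energy bound]\label{improve}
We have $\sup_{t\in I_*}\|\nabla v(t)\|_2^2\le\E/2$.
\end{proposition}

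\subsection{Conclusion of the argument}\label{conclusion-sec}

\begin{proof}[Proof of Theorem \ref{main}]
First let $u_0\in H^\infty$. Since $v(0)=0$, Proposition \ref{improve} and
continuity show that \eqref{boot} holds for every $T_*$. Negative times are
handled by time reversal. By Proposition \ref{spacetime} and \eqref{q1} we
have, on all of $\R$,
\begin{equation}\label{final}
\|\nabla v\|_{L^\infty_tL^2_x}^2\le\E,\qquad
\|u\|_{L^4_tL^\infty_x}\lesssim R^4,\qquad\sum_Ng_N\lesssim R^{100}.
\end{equation}
Also $\|u\|_{L^{10}_{t,x}}^{10}\le\|u\|_{L^4_tL^\infty_x}^4
\|u\|_{L^\infty_tL^6_x}^6\lesssim R^{16}\E^3$. So \eqref{main-st} and
\eqref{main-en} hold with $\E^3$ in place of $C_q(A)$, and Lemma \ref{choice}
bounds $\E^3$ as claimed.

For general $u_0$, the data $(P_{\le2^n}-P_{\le2^{-n}})u_0$ lie in $H^\infty$,
have norm at most $A$, and converge to $u_0$ in $\B q$. Their solutions are
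bounded in $L^\infty_t\B q\cap L^4_tL^\infty_x$, so they form a Cauchy sequence
there by Lemma \ref{lip}. By \eqref{tame} the nonlinearities converge in
$L^1_t\B q$, so the limit is a solution. The bounds pass to the limit by
Fatou's lemma. Uniqueness, on any compact time interval, follows from Lemma
\ref{lip}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{scat}]
The last bound in \eqref{final} also passes to the limit, so
$F(u)\in L^1_t\dot H^1_x$. We may therefore take
$u_\pm=u_0-i\int_0^{\pm\infty}e^{-it\Delta}F(u(t))\,dt$.

Given $u_+\in\B q$, the $L^4_tL^\infty_x$ norm of $e^{it\Delta}u_+$ on
$[T,\infty)$ is at most $\eps$ for large $T$. For small $\eps$, \eqref{four-b}
and \eqref{tame} show that
$f\mapsto e^{it\Delta}u_++i\int_t^\infty e^{i(t-s)\Delta}F(f(s))\,ds$ is a
contraction of the set of $f\in C^0([T,\infty);\B q)$ with
$\|f\|_{L^\infty_t\B q}\le\|u_+\|_{\B q}+1$ and
$\|f\|_{L^4_tL^\infty_x}\le2\eps$. By Theorem \ref{main} the fixed point
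extends to a global solution, with bounds depending only on $\|u_+\|_{\B q}$.
Thus $u_0\mapsto u_+$ is onto. Lemma \ref{lip}, with $t_0=0$ and with
$t_0\to\infty$, gives injectivity and both Lipschitz bounds. The same argument
applies to $u_-$.
\end{proof}

\section{Interaction Morawetz: Estimates relative to a background}
\label{morawetz-sec}

In this section and the next, the only information used about the solution $u$
is \eqref{bdd}. This bound is invariant under dyadic rescaling, so we may
normalize one frequency at a time to be $1$.

\begin{lemma}\label{relative}
Let $I\subset I_*$ be a compact interval and $s\in I$. Let $z$ be smooth on
$I$, with
\[
iz_t+\Delta z=F(z)+e,\qquad\|z\|_{L^\infty_t\B4}\lesssim\E^{1/2}.
\]
Put $w:=u-z$ and $\zeta:=|z|+|\nabla z|$, and for $J\subset I$ put
\[
H(J):=\sup_y\int_J\int\frac{|w|^6}{|x-y|}\,dx\,dt.
\]
Let $0<m\le\E$ and $h:=(m\E)^{1/2}$. Suppose that
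\begin{equation}\label{rel-1}
\|w(s)\|_2^2+\|e\|_{L^1_tH^1_x}^2\lesssim m,\qquad
\|\zeta\|_{L^4_tL^\infty_x}\lesssim1,
\end{equation}
and that for all compact intervals $J$ with $s\in J\subset I$,
\begin{equation}\label{rel-2}
\int_J\int\zeta^2|w|^6\,dx\,dt\lesssim\frac\eta\E\,(H(J)+h).
\end{equation}
Then, on $I$,
\[
\|w\|_{L^\infty_tL^2_x}^2\lesssim m,\qquad\|w\|_{L^4_{t,x}}^4\lesssim mh,
\qquad\big\||w|^5\big\|_{L^2_tL^1_x}^2\lesssim\E^5.
\]
\end{lemma}

\begin{proof}
Let $\cA(J):=\int_J\int|w|^5\zeta\,dx\,dt$, and suppose that $s\in J$ and
$\cA(J)\le m$. The function $w$ solves $iw_t+\Delta w=\cN:=G-e$, with $G$ as in
Lemma \ref{brackets}. That lemma gives
\[
\|\{\cN,w\}_m\|_1\lesssim\int|w|^5\zeta\,dx+\|\zeta\|_\infty^4\|w\|_2^2
+\|e\|_2\|w\|_2.
\]
By \eqref{mass}, \eqref{rel-1} and Gronwall's inequality,
\begin{equation}\label{rel-mass}
\sup_J\|w\|_2^2+\int_J\|\{\cN,w\}_m\|_1\,dt\lesssim m.
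\end{equation}
Hence on $J$ we have
\begin{equation}\label{rel-half}
|\cM_y|\lesssim\|w\|_{\dot H^{1/2}}^2\lesssim\sum_N\min(Nm,\E/N)\lesssim h,
\qquad|\cM|\lesssim mh.
\end{equation}

Next we bound $\cF_y$ from below. We use Lemma \ref{brackets} and the identity
$\{e,w\}_p=\nabla\Re(e\bar w)-2\Re(w\nabla\bar e)$, and integrate the gradient
terms by parts; the divergence of $\frac{x-y}{|x-y|}$ is $\frac2{|x-y|}$. By
the Hardy inequalities
$\||x-y|^{-1/2}w\|_2\lesssim\|w\|_{\dot H^{1/2}}$ and
$\||x-y|^{-1}e\|_2\lesssim\|\nabla e\|_2$, we obtain
\[
\cF_y\ge2\int\frac{|w|^6}{|x-y|}\,dx-C\,\mathrm{err}(t),
\]
where
\[
\mathrm{err}(t):=\int|w|^5\zeta\,dx
+\|\zeta\|_\infty^4\big(\|w\|_2^2+\|w\|_{\dot H^{1/2}}^2\big)
+\|\nabla e\|_2\|w\|_2
\]
does not depend on $y$. Since $m\le h$, we have
$\int_J\mathrm{err}(t)\,dt\lesssim h$. Integrating \eqref{one} and \eqref{two}
over $J$, and using \eqref{rel-mass} and \eqref{rel-half}, we find
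\[
H(J)\lesssim h,\qquad\int_J\|w\|_4^4\,dt\lesssim mh.
\]
Cauchy--Schwarz and \eqref{rel-2} now give
\begin{equation}\label{close}
\cA(J)^2\le\int_J\|w\|_4^4\,dt\cdot\int_J\int\zeta^2|w|^6\,dx\,dt
\lesssim mh\cdot\frac\eta\E h=\eta m^2.
\end{equation}
So $\cA(J)\le m/2$. Since $\cA(J)$ is continuous in the endpoints of $J$ and
vanishes for $J=\{s\}$, all these bounds hold for $J=I$. The last claim of the
lemma follows from
$\|w\|_5^{10}\le\|w\|_4^4\|w\|_6^6\lesssim\E^3\|w\|_4^4$ and $mh\le\E^2$.
\end{proof}

\section{Frequency gap at one time $\implies$ quiet time}\label{quiet-sec}

We now prove Proposition \ref{quiet}. One application of Lemma \ref{relative}
does not suffice, because the $L^4_{t,x}$ norm says little about very high
frequencies. We therefore apply the lemma on a nested sequence of intervals,
raising the frequency at each step by the factor
\[
\rho:=\E^6.
\]

\begin{definition}
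A pair $(s,\nu)$ is \emph{good} if $I(s,\nu):=[s,s+\Lambda\nu^{-2}]$ is
contained in $I_*$ and
\[
\nu\int_{I(s,\nu)}\|e^{i(t-s)\Delta}u_{\le\nu}(s)\|_\infty^2\,dt\le\E^{-4}.
\]
\end{definition}

\subsection{An averaging argument}

\begin{lemma}\label{average}
Let $J=[a,a+T]\subset I_*$ with $T\ge\Lambda$. Suppose that $F(u)=F_1+F_2$ on
$J$, where $\|F_1\|_{L^2_tL^1_x}^2\lesssim\E^5$, and that the function
\[
\Theta(t):=\|P_{\le\rho}e^{i(t-a)\Delta}u(a)\|_\infty
+\int_J\|P_{\le\rho}e^{i(t-t')\Delta}F_2(t')\|_\infty\,dt'
\]
obeys $\|\Theta\|_{L^2(J)}^2\lesssim\E T/\Lambda$. Then there is a good pair
$(s,\rho)$ such that $I(s,\rho)$ lies in the right half of $J$.
\end{lemma}

\begin{proof}
Let $\tau=\Lambda\rho^{-2}\le T/4$, and let $f(t)=\|F_1(t)\|_1$, extended by
zero outside $J$. For $s\in J$ and $t\ge s$, Duhamel's formula and \eqref{disp}
give
\[
\|e^{i(t-s)\Delta}u_{\le\rho}(s)\|_\infty
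\lesssim\Theta(t)+\int_a^s\min(\rho^3,(t-t')^{-3/2})f(t')\,dt'.
\]
By Minkowski's inequality, the $L^2_t([s,s+\tau])$ norm of the last term is at
most $\int_0^\infty k(r)f(s-r)\,dr$, where
\[
k(r):=\|\min(\rho^3,t^{-3/2})\|_{L^2_t([r,r+\tau])}
\lesssim\min(\rho^2,r^{-1},\tau^{1/2}r^{-3/2}).
\]
Thus $\|k\|_{L^1}\lesssim\log\Lambda$. By Fubini's theorem and Young's
inequality, the mean of
\[
\rho\int_s^{s+\tau}\|e^{i(t-s)\Delta}u_{\le\rho}(s)\|_\infty^2\,dt
\]
over $s\in[a+T/2,a+3T/4]$ is
\[
\lesssim\frac\rho T\Big(\tau\|\Theta\|_{L^2(J)}^2+\E^5\log^2\Lambda\Big)
\lesssim\frac\E\rho+\frac{\rho\E^5\log^2\Lambda}\Lambda\lesssim\E^{-5}.
\]
So some $s$ in this range gives a good pair.
\end{proof}

\begin{lemma}\label{iterate}
Let $(s,\nu)$ be good. Then $F(u)=F_1+F_2$ on $I(s,\nu)$, with
\begin{equation}\label{split}
\|F_1\|_{L^2_tL^1_x}\lesssim\E^{5/2}\nu^{-3/2},\qquad
\|F_2\|_{L^1_tL^2_x}\lesssim\E^{-5/2}\nu^{-1}.
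\end{equation}
Moreover there is a good pair $(s',\rho\nu)$ such that $I(s',\rho\nu)$ lies in
the right half of $I(s,\nu)$.
\end{lemma}

\begin{proof}
Rescale so that $\nu=1$. We apply Lemma \ref{relative} on $I(s,1)$ with
\[
z=e^{i(t-s)\Delta}u_{\le1}(s),\qquad e=-F(z),\qquad m=h=\E.
\]
By Bernstein's inequality, $\|\zeta\|_{L^2_tL^\infty_x}^2\lesssim\E^{-4}$ and
$\|\zeta\|_{L^\infty_{t,x}}\lesssim\E^{1/2}$. Therefore
$\|\zeta\|_{L^4_tL^\infty_x}^4\lesssim\E^{-3}$ and
\[
\|e\|_{L^1_tH^1_x}\lesssim\|\zeta\|_{L^2_tL^\infty_x}^2
\|z\|_{L^\infty_tL^6_x}^3\lesssim\E^{-5/2},\qquad
\iint\zeta^2|w|^6\lesssim\E^{-4}\E^3\le\eta.
\]
Also $\|w(s)\|_2^2=\|u_{>1}(s)\|_2^2\lesssim\E$. So the lemma applies. Let
$F_1=F(u)1_{|w|>|z|}$ and $F_2=F(u)-F_1$. Then $|F_1|\lesssim|w|^5$ and
$|F_2|\lesssim|z|^5$, which proves \eqref{split}.

We now use Lemma \ref{average} with $J=I(s,1)$ and $T=\Lambda$. Its hypothesis
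holds because, by \eqref{L2inf} and Minkowski's inequality,
\[
\|\Theta\|_{L^2(J)}\lesssim\|z\|_{L^2_tL^\infty_x}
+\sum_{N>1}N^{1/2}\|u_N(s)\|_2+\rho^{1/2}\|F_2\|_{L^1_tL^2_x}
\lesssim\E^{1/2}.\qedhere
\]
\end{proof}

\subsection{Persistence of the gap}

Let $(s,\nu)$ and $J$ be as in Proposition \ref{quiet}, and rescale so that
$\nu=1$. Thus $|J|\le\Lambda^2$. Let $z_1$ be the solution of the nonlinear
equation with
\[
z_1(s)=\sum_{\sigma<N\le1}u_N(s),\qquad\text{and let}\qquad
z_2:=e^{i(t-s)\Delta}u_{\le\sigma}(s).
\]
Write $\zeta_j=|z_j|+|\nabla z_j|$. The gap condition gives
$\|\nabla z_1(s)\|_{H^1}^2\lesssim\eta/\E$. We have
$\|\nabla F(z_1)\|_{H^1}\lesssim\|\zeta_1\|_\infty^4\|\nabla z_1\|_{H^1}$. So
\eqref{four-b} with $q=2$, applied to $z_1$ and $\nabla z_1$, and a continuity
argument give
\begin{equation}\label{z1}
\|\nabla z_1\|_{L^\infty_tH^1_x}+\|\zeta_1\|_{L^4_tL^\infty_x}
+\|\nabla F(z_1)\|_{L^1_tH^1_x}\lesssim(\eta/\E)^{1/2}.
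\end{equation}
By \eqref{bdd}, Bernstein's inequality and \eqref{embed},
\begin{equation}\label{z2}
\|\zeta_2\|_{L^\infty_{t,x}}\lesssim(\sigma\E)^{1/2},\qquad
\|\zeta_2\|_{L^\infty_tL^6_x}\lesssim\E^{1/2}.
\end{equation}

We apply Lemma \ref{relative} on $J$ with
\[
z=z_1+z_2,\qquad e=F(z_1)-F(z),\qquad m=\E^{-1},\qquad h=1.
\]
The gap condition and \eqref{bdd} give
$\|w(s)\|_2^2=\|u_{>1}(s)\|_2^2\lesssim\eta/\E+\sigma^2\E\lesssim m$. By
\eqref{z1} and \eqref{z2}, $\|\zeta_1+\zeta_2\|_{L^4_tL^\infty_x}\lesssim1$ on
$J$. Since $|e|+|\nabla e|\lesssim\zeta_2(\zeta_1+\zeta_2)^4$,
\[
\|e\|_{L^1_tH^1_x}\lesssim\|\zeta_2\|_{L^\infty_{t,x}}
\|\zeta_1+\zeta_2\|_{L^1_tL^\infty_x}\|\zeta_1+\zeta_2\|_{L^\infty_tL^6_x}^3
\lesssim(\sigma\E)^{1/2}\Lambda^{3/2}\E^{3/2}\le\E^{-1}.
\]
This proves \eqref{rel-1}. If $s\in J'\subset J$, then Lemma \ref{weighted}
with $\mu=|w|^6$, applied to $z_1$ and $\nabla z_1$, gives
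\[
\int_{J'}\int\zeta_1^2|w|^6\,dx\,dt\lesssim\frac\eta\E H(J').
\]
Also $\int_J\int\zeta_2^2|w|^6\lesssim\Lambda^2\sigma\E^4\le\eta/\E$. This
proves \eqref{rel-2}. We conclude that
\begin{equation}\label{w0}
\|w\|_{L^\infty_tL^2_x}^2\lesssim\E^{-1},\qquad
\big\||w|^5\big\|_{L^2_tL^1_x}^2\lesssim\E^5\qquad\text{on }J.
\end{equation}
The free wave $z_2$ does not contribute to $u(t)-e^{i(t-s)\Delta}u(s)$. So
\eqref{quiet-a} follows from \eqref{z1} and \eqref{w0}.

Now suppose that $J=[a_0,a_0+\Lambda^2]$. Let $F_1=(F(u)-F(z))1_{|w|>|z|}$, so
that $|F_1|\lesssim|w|^5$. Then $F_2:=F(u)-F_1$ equals $F(z_1)+F_3$, where
$|F_3|\lesssim|z|^4|w|+|e|$ and hence $\|F_3\|_{L^1_tL^2_x}\lesssim1$.

We estimate the function $\Theta$ of Lemma \ref{average} in $L^2(J)$. By
\eqref{four-b}, \eqref{z1} and H\"older's inequality in time, $z_1(a_0)$ and
$F(z_1)$ contribute $O(|J|^{1/4})=O(\Lambda^{1/2})$. By \eqref{z2}, $z_2(a_0)$
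contributes $O(1)$. By \eqref{L2inf}, $w(a_0)$ and $F_3$ contribute
$O(\rho^{1/2})$. So $\|\Theta\|_{L^2(J)}^2\lesssim\Lambda=|J|/\Lambda$, and
Lemma \ref{average} provides a good pair $(s_1,\rho)$ with $I(s_1,\rho)$ in the
right half of $J$.

\subsection{The quiet time}

We keep the normalization $\nu=1$. By Lemma \ref{iterate} there are good pairs
$(s_j,\rho^j)$, $j\ge1$, such that each interval $I_j=I(s_j,\rho^j)$ contains
$I_{j+1}$ in its right half. Let $t_*$ be their common point. It lies in the
right half of $J$, and
\[
t_*-s_j\ge\tfrac12\Lambda\rho^{-2j}.
\]

Let $N>1$ and $t\ge t_*$. Choose $j\ge1$ with
$\E^{-16}<N\rho^{-j}\le\E^{-10}$. For the times before $s_j$, the dispersive
estimate, \eqref{L1} and \eqref{bdd} give
\begin{align*}
\int_0^{s_j}\|e^{i(t-t')\Delta}P_NF(u(t'))\|_\infty\,dt'
&\lesssim N^{-1/2}\E^{5/2}(t-s_j)^{-1/2}\\
&\lesssim N^{1/2}\E^{5/2}\Lambda^{-1/2}\frac{\rho^j}N\le N^{1/2}\E^{-12}.
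\end{align*}
On $[s_j,t_*]\subset I_j$ we use \eqref{split}. The function
$\min(N^3,|t|^{-3/2})$ in \eqref{disp} has $L^2_t$ norm $O(N^2)$, so
\begin{align*}
\int_{s_j}^{t_*}\|e^{i(t-t')\Delta}P_NF(u(t'))\|_\infty\,dt'
&\lesssim N^2\|F_1\|_{L^2_tL^1_x}+N^{3/2}\|F_2\|_{L^1_tL^2_x}\\
&\lesssim N^{1/2}\big(\E^{5/2}\E^{-15}+\E^{-5/2}\E^{-10}\big)
\lesssim N^{1/2}\E^{-12}.
\end{align*}
Since $D(t)=-i\int_a^{t_*}e^{i(t-t')\Delta}F(u(t'))\,dt'$, we obtain
$\|D_N(t)\|_\infty\lesssim N^{1/2}\E^{-12}$.

Let $b_N=N\|D_N\|_2$. By \eqref{bdd}, $\sum b_N^4\lesssim\E^2$. H\"older's
inequality gives
$\gamma_N(D(t))^2\le b_NN^{-1/2}\|D_N(t)\|_\infty\lesssim\E^{-10}$. By
\eqref{xfree}, $x_N(D;[t_*,\infty))\lesssim\min(b_N,\E^{-4})$. Hence
\[
\sum_{N>1}x_N(D;[t_*,\infty))^6\lesssim\E^{-8}\sum_Nb_N^4\lesssim\E^{-6}.
\]
This proves \eqref{quiet-b}, and with it Proposition \ref{quiet}. \qed

\section{Free evolution dispersed $\implies$ no concentration}\label{cause-sec}

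We now prove Proposition \ref{cause}. Fix $N$ and $t_0\in I_*\setminus\cT_N$.
We use a gap below $N$ to go back to a quiet time, and then run the small data
theory forwards. The free evolution may still concentrate at much higher
frequencies, namely on the set of times
\[
\Phi:=\bigcup_{M\in\cS:\ M>RN}\Phi_M.
\]
We use gaps above $N$ to step over these times.

\subsection{Going back to a quiet time}

By Lemma \ref{gaps} there is a gap $(t_0,\nu)$ with $N/R<\sigma\nu<\nu<N$. Put
$T=\Lambda^2\nu^{-2}$, so that $T\le R^2N^{-2}$. If $t_0<T$, let $t_1=0$.
Otherwise let $t_1$ be a quiet time for this gap and the interval
$[t_0-T,t_0]$. Put $I=[t_1,t_0]$ and $U(t)=e^{i(t-t_1)\Delta}u(t_1)$. We claim
that
\begin{equation}\label{U}
\|U\|_{X(I\setminus\Phi)}+\gamma_N(U(t_0))\lesssim\eta.
\end{equation}

Since $t_0\notin\cT_N$, the interval $I$ misses $\Phi_M$ for each $M\in\cS$
with $N/R\le M\le RN$. So \eqref{tail}, \eqref{gamma}, \eqref{xfree} and
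\eqref{off} give
\begin{equation}\label{lin-small}
\Big(\sum_{M>\sigma\nu}x_M(\ul;I\setminus\Phi)^6\Big)^{1/6}
+\gamma_N(\ul(t_0))\lesssim\eta.
\end{equation}
By \eqref{bdd} and the second bound in \eqref{xfree}, the frequencies
$M\le\sigma\nu$ contribute $O((\sigma\Lambda)^{1/8}\E^{1/2})=O(\eta)$ to
$\|U\|_{X(I)}$. If $t_0<T$ then $U=\ul$, and \eqref{U} follows.

Suppose that $t_0\ge T$. The frequencies $\sigma\nu<M\le\nu$ contribute
$O(\E^{-1/2})$, by the gap condition, \eqref{quiet-a} and \eqref{xfree}. For
the frequencies $M>\nu$, which include $N$, apply \eqref{quiet-b} with $a=0$ to
$D=U-\ul$, and then use \eqref{lin-small}. This proves \eqref{U}.

\subsection{Stepping over high frequency concentrations}

We construct consecutive intervals $[a_j,b_j]\subset I$ as follows. Start with
$b_0=t_1$. If $\Phi\cap(b_{j-1},t_0]$ is empty, stop. Otherwise let $a_j$ be
its infimum, and use Lemma \ref{gaps} to choose a gap $(a_j,\nu_j)$ with
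$N<\nu_j\le RN$. If $a_j+\Lambda^2\nu_j^{-2}>t_0$, put $b_j=t_0$ and stop.
Otherwise let $b_j$ be a quiet time for this gap and the interval
$[a_j,a_j+\Lambda^2\nu_j^{-2}]$, and continue.

The set $\Phi$ is covered by at most $K'$ closed intervals of length at most
$(RN)^{-2}$, and each $a_j$ lies in one of them. Also
$a_{j+1}-a_j\ge\frac12\Lambda^2\nu_j^{-2}>(RN)^{-2}$. So the construction
produces at most $K'$ intervals. Put
\[
\Omega:=I\setminus\bigcup_{j\ge1}[a_j,b_j],\qquad
D_j(t):=e^{i(t-b_j)\Delta}u(b_j)-e^{i(t-a_j)\Delta}u(a_j).
\]
Then $\Omega\cap\Phi\subset\{t_1\}$. For $t\in\Omega\cup\{t_0\}$, Duhamel's
formula reads
\begin{equation}\label{skip}
u(t)=U(t)+\sum_{j\ge1:\ b_j\le t}D_j(t)
-i\int_{\Omega\cap[t_1,t]}e^{i(t-t')\Delta}F(u(t'))\,dt'.
\end{equation}
We have
\begin{equation}\label{Dj}
\|D_j\|_{X([b_j,t_0])}+\gamma_N(D_j(t_0))\lesssim\E^{-1/2}.
\end{equation}
For the second term this follows from \eqref{quiet-a}, because $N<\nu_j$. The
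first term vanishes if $b_j=t_0$. Otherwise $b_j$ is a quiet time, and we use
\eqref{quiet-a} at frequencies up to $\nu_j$ and \eqref{quiet-b} above $\nu_j$.

Let $\chi(t)=\|u\|_{X(\Omega\cap[t_1,t])}$. This function is continuous, since
$u$ is smooth, and it vanishes at $t_1$. By \eqref{skip}, \eqref{U},
\eqref{Dj}, Lemma \ref{exotic} and \eqref{Kprime},
\[
\chi(t)\lesssim\eta+K'\E^{-1/2}+\chi(t)^5\lesssim\eta+\chi(t)^5.
\]
Hence $\chi(t_0)\lesssim\eta$. Now take $t=t_0$ in \eqref{skip}. The same
estimates give
\[
\gamma_N(u(t_0))\lesssim\eta+K'\E^{-1/2}+\chi(t_0)^5\lesssim\eta.
\]
This proves Proposition \ref{cause}. \qed

\section{Rare concentration $\implies$ spacetime bounded}\label{st-sec}

We now prove Proposition \ref{spacetime}. In this section and the next, all
spacetime norms are taken over $I_*$, and
\[
s_N:=N\|u_N\|_S.
\]
Since $u$ is smooth and $I_*$ is compact, $\|s_N\|_{\ell^4}$ is finite.

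Let $N(t)$ be the largest $N$ with $t\in\cT_N$, or $0$ if there is none. By
\eqref{T-size},
\[
\int N(t)^2\,dt\le\sum_NN^2|\cT_N|\lesssim KLK'R^2\lesssim R^3.
\]
Split $u=u^\flat+u^\sharp$ with $u^\flat(t)=P_{\le N(t)}u(t)$. By Bernstein's
inequality and \eqref{bdd}, $\|u^\flat(t)\|_\infty^4\lesssim\E^2N(t)^2$. By
Proposition \ref{cause} and \eqref{embed},
\[
\|u^\sharp(t)\|_{L^{6,\infty}}\lesssim\sup_{N>N(t)}\gamma_N(u(t))\lesssim\eta.
\]
So \eqref{strich}, \eqref{flat} and \eqref{sharp-est} give
\[
s_N\lesssim c_N+\sum_{M>N/32}\frac NM
\Big(\eta^4s_M+\E^2\int_{I_*}N(t)^2\,M\|u_M(t)\|_2\,dt\Big).
\]
Take $\ell^4$ norms, using Young's and Minkowski's inequalities and
\eqref{bdd}:
\[
\|s_N\|_{\ell^4}\lesssim A+\eta^4\|s_N\|_{\ell^4}+\E^{5/2}R^3.
\]
Thus $\|s_N\|_{\ell^4}\lesssim R^4$, and
$\|u\|_{L^4_tL^\infty_x}\lesssim R^4$ by \eqref{four}. Finally, \eqref{flat}
with $f^\flat=u$ and $f^\sharp=0$ gives
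\[
\|g_N\|_{\ell^4}\lesssim\|u\|_{L^4_tL^\infty_x}^4\|s_N\|_{\ell^4}
\lesssim R^{20}.
\]
This proves Proposition \ref{spacetime}. \qed

\section{Preventing energy intake}\label{energy-sec}

We now prove Proposition \ref{improve}. Write $r(N)=\dist(N,\cS)$, and note
that $r$ takes each value at most $2K$ times. Define
\[
\Gamma_0:=\{N:r(N)>L\},\qquad\Gamma_j:=\{N:r(N)\ge1000jL\}\quad(j=1,2,3).
\]

\subsection{Estimates for frequencies far from $\cS$}

We improve the bounds of the previous section in three steps, moving further
from $\cS$ each time.

By Proposition \ref{cause}, \eqref{T-size} and \eqref{embed},
$\|u_{\Gamma_0}\|_{L^\infty_tL^{6,\infty}_x}\lesssim\eta$. We estimate
$F(u_{\Gamma_0})$ by \eqref{sharp-est}, and $F(u)-F(u_{\Gamma_0})$ by
\eqref{q2} and Proposition \ref{spacetime}. Since
$\dist(N,\Gamma_0^c)\ge r(N)-L$, we obtain for every $N$
\begin{equation}\label{recur}
s_N\lesssim c_N+\eta^4\sum_{M>N/32}\frac NMs_M+R^{101}2^{-r(N)/4}.
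\end{equation}
Let $\omega_N=\min(1,R^{-125}2^{r(N)/8})$. Then $\omega_N=1$ on $\Gamma_1$, and
$\omega_N\le2^{\dist(M,N)/8}\omega_M$ for all $M,N$. Multiplying \eqref{recur}
by $\omega_N$ and taking $\ell^4$ norms, we get
\[
\|\omega_Ns_N\|_{\ell^4}\lesssim A+\eta^4\|\omega_Ns_N\|_{\ell^4}+KR^{-24}.
\]
Therefore, using \eqref{four},
\begin{equation}\label{G1}
\|s_N\|_{\ell^4(\Gamma_1)}+\|u_{\Gamma_1}\|_{L^4_tL^\infty_x}\lesssim A.
\end{equation}

For $j=2,3$ and $N\in\Gamma_j$ we have
$\dist(N,\Gamma_{j-1}^c)\ge1000L+(r(N)-1000jL)$. So \eqref{q2} gives
\begin{equation}\label{cross}
\sum_{N\in\Gamma_j}N\|P_N(F(u)-F(u_{\Gamma_{j-1}}))\|_{L^1_tL^2_x}
\lesssim KR^{-250}R^{100}\lesssim1.
\end{equation}
Take $j=2$, and estimate $F(u_{\Gamma_1})$ by \eqref{flat} and \eqref{G1}. This
yields $\|y_N\|_{\ell^4(\Gamma_2)}\lesssim A^5$. Then take $j=3$, and estimate
$F(u_{\Gamma_2})$ by \eqref{q1}. This yields
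\begin{equation}\label{G3}
\sum_{N\in\Gamma_3}g_N\lesssim1+\sum_{N\in\Gamma_2}y_N^5\lesssim A^{25}.
\end{equation}

\subsection{The energy of the Duhamel term}

The smooth solution $u$ conserves its energy, and $\ul$ conserves its kinetic
energy. We have no bound for either quantity, but subtracting them gives
\[
\frac12\|\nabla v(t)\|_2^2+\Re\langle\nabla v(t),\nabla\ul(t)\rangle
+\frac16\|u(t)\|_6^6=\frac16\|u_0\|_6^6\lesssim A^6.
\]
Hence, for $t\in I_*$,
\[
\|\nabla v(t)\|_2^2\lesssim A^6+\sum_NN\|v_N(t)\|_2\,(c_{N/2}+c_N+c_{2N}).
\]
Since $N\|v_N(t)\|_2\le g_N$, the terms with $N\in\Gamma_3$ contribute
$O(A^{26})$ by \eqref{G3}. There are at most $6000KL$ other terms. By
Cauchy--Schwarz, \eqref{boot} and \eqref{E-cond}, they contribute
\[
\lesssim\E^{1/2}\Sigma(6000KL)^{1/2}\lesssim\E^{1/2}(K\Sigma(L))^{1/2}
\le\eta^{1/2}\E.
\]
Thus $\|\nabla v(t)\|_2^2\lesssim A^{26}+\eta^{1/2}\E\lesssim\eta^{1/2}\E$. As
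$\eta$ is small, this proves Proposition \ref{improve}, and the proof of
Theorem \ref{main} is complete. \qed

\section{Remarks}\label{remarks-sec}

We first show that \eqref{main-st} cannot be extended to any larger $q$.

\begin{proposition}\label{sharp}
Let $q>4$ and $\delta>0$. The solutions of \eqref{nls} with Schwartz data
obeying $\|u_0\|_{\B q}\le\delta$ form an unbounded subset of
$L^4_tL^\infty_x$.
\end{proposition}

\begin{proof}
The norms decrease with $q$, so we may assume $q\le5$. Fix a nonzero Schwartz
function $\phi$ with Fourier support in $\frac12\le|\xi|\le2$, and a large
$\lambda\in2^\Z$. Let
\[
u_0(x)=\eps n^{-1/q}\sum_{k=1}^n\lambda^{k/2}\phi(\lambda^kx).
\]
Then $\|u_0\|_{\B q}\lesssim\eps$, uniformly in $n$. By \eqref{q1},
$\|y_N\|_{\ell^5}\lesssim\eps+\|y_N\|_{\ell^5}^5$ on every interval $[0,T]$.
For small $\eps$, a continuity argument gives $\|y_N\|_{\ell^5}\lesssim\eps$.
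So $\|u-e^{it\Delta}u_0\|_{L^4_tL^\infty_x([0,\infty))}\lesssim1$ by \eqref{q1}
and \eqref{four-b}.

For $\lambda^{-2k}\le t\le2\lambda^{-2k}$, the free evolution of the $k$th
summand has supremum $\gtrsim\lambda^{k/2}$. That of the $j$th summand is
$O(\lambda^{j/2}\min(1,\lambda^{3(k-j)}))$. The $k$th term dominates the sum of
the others when $\lambda$ is large. Hence
$\int_0^\infty\|e^{it\Delta}u_0\|_\infty^4\,dt\gtrsim\eps^4n^{1-4/q}$, which
tends to infinity with $n$.
\end{proof}

This obstruction is linear, and it concerns only the $L^4_tL^\infty_x$ norm. It
is natural to conjecture that large data global well-posedness and scattering
hold in $\B q$ for every $q<\infty$, with an $L^{10}_{t,x}$ bound for $q\le10$.
We have not proved this. The limitation of our method is in \eqref{close},
which needs the energy in the gap to be small compared with $1/\E$. To go
further along these lines, one would need a version of Proposition \ref{quiet}
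for gaps of energy $\E^{-\beta}$ with $\beta<1$.

We have not tried to optimize the powers of $A$. For $q=2$, the bound
\eqref{main-st} has the same form as Tao's bound \cite{Tao} for radial
solutions. It is exponential because the solution is allowed to move across $L$
dyadic frequencies, and our argument does not decide whether a polynomial bound
holds. The two further exponentials at $q=4$ come entirely from the
pigeonholing in Lemma \ref{choice}.

\begin{thebibliography}{99}

\bibitem{BSW} R. Bai, J. Shen and Y. Wu, \emph{Large global solutions for
energy-critical nonlinear Schr\"odinger equation}, arXiv:2112.15092.

\bibitem{BL} J. Bergh and J. L\"ofstr\"om, \emph{Interpolation Spaces: An
Introduction}, Springer, 1976.

\bibitem{B98} J. Bourgain, \emph{Refinements of Strichartz' inequality and
applications to 2D-NLS with critical nonlinearity}, Internat. Math. Res.
Notices (1998), 253--283.

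\bibitem{B99} J. Bourgain, \emph{Global wellposedness of defocusing critical
nonlinear Schr\"odinger equation in the radial case}, J. Amer. Math. Soc.
\textbf{12} (1999), 145--171.

\bibitem{CW} T. Cazenave and F. B. Weissler, \emph{The Cauchy problem for the
critical nonlinear Schr\"odinger equation in $H^s$}, Nonlinear Anal.
\textbf{14} (1990), 807--836.

\bibitem{CKSTT04} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao,
\emph{Global existence and scattering for rough solutions of a nonlinear
Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. \textbf{57} (2004),
987--1014.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao,
\emph{Global well-posedness and scattering for the energy-critical nonlinear
Schr\"odinger equation in $\R^3$}, Ann. of Math. \textbf{167} (2008), 767--865;
arXiv:math/0402129.

\bibitem{Ge} P. Germain, \emph{Global infinite energy solutions of the critical
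semilinear wave equation}, Rev. Mat. Iberoam. \textbf{24} (2008), 463--497.

\bibitem{Gr} M. Grillakis, \emph{On nonlinear Schr\"odinger equations}, Comm.
Partial Differential Equations \textbf{25} (2000), 1827--1844.

\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J.
Math. \textbf{120} (1998), 955--980.

\bibitem{KMV} R. Killip, J. Murphy and M. Visan, \emph{Almost sure scattering
for the energy-critical NLS with radial data below $H^1(\R^4)$}, Comm. Partial
Differential Equations \textbf{44} (2019), 51--71.

\bibitem{KV} R. Killip and M. Visan, \emph{Global well-posedness and scattering
for the defocusing quintic NLS in three dimensions}, Anal. PDE \textbf{5}
(2012), 855--885.

\bibitem{Clay} R. Killip and M. Visan, \emph{Nonlinear Schr\"odinger equations
at critical regularity}, Clay Math. Proc. \textbf{17} (2013), 325--437.

\bibitem{KS} Y. Koh and I. Seo, \emph{Strichartz estimates for Schr\"odinger
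equations in weighted $L^2$ spaces and their applications}, arXiv:1503.04268.

\bibitem{LS} J.-E. Lin and W. Strauss, \emph{Decay and scattering of solutions
of a nonlinear Schr\"odinger equation}, J. Funct. Anal. \textbf{30} (1978),
245--263.

\bibitem{Pl} F. Planchon, \emph{Self-similar solutions and Besov spaces for
semi-linear Schr\"odinger and wave equations}, Journ\'ees \'Equations aux
d\'eriv\'ees partielles (1999), Exp. No. 9, 1--11.

\bibitem{Sch} R. Schippa, \emph{Infinite-energy solutions to energy-critical
nonlinear Schr\"odinger equations in modulation spaces}, arXiv:2204.01001.

\bibitem{SZ} Q. Su and Z. Zhao, \emph{Scattering below the ground state for the
three-dimensional focusing energy-critical NLS}, arXiv:2609.30228.

\bibitem{Tao} T. Tao, \emph{Global well-posedness and scattering for the
higher-dimensional energy-critical nonlinear Schr\"odinger equation for radial
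data}, New York J. Math. \textbf{11} (2005), 57--80.

\bibitem{TV} T. Tao and M. Visan, \emph{Stability of energy-critical nonlinear
Schr\"odinger equations in high dimensions}, Electron. J. Differential
Equations (2005), No. 118.

\end{thebibliography}

\end{document}
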